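\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Rt}{\mathrm{R}}

\begin{document}
\title{Newton polyhedra and the order of the leading pole}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The Newton polyhedron $\Gamma$ of a phase function $f$ controls the decay of
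the oscillating integral
$$I(t)=\int_{\R^n}e^{itf(x)}\varphi(x)\,dx .$$
Suppose that $f$ is analytic, singular at the origin and non-degenerate with
respect to $\Gamma$, and that $\varphi$ has small support. Let
$(-1/s_0,\ldots,-1/s_0)$ be the point where the diagonal enters $\Gamma$, let
$\tau_0$ be the smallest face through this point, and let $\rho$ be its
codimension. Varchenko \cite{Var} proved that
$I(t)=O(t^{s_0}(\log t)^{\rho-1})$. Similarly, if $f$ is complex and
$s_0\notin\Z$, the local zeta function $Z(s)$ of $f$ has a pole of order at
most $\rho$ at $s_0$. For $s_0>-1$ both bounds are attained. Beyond this range
cancellation occurs, and the problem is to find the true order.

Denef, Nicaise and Sargos \cite[Theorems 1 and 4]{DNS} expressed the
coefficient of the expected leading term as a principal value integral.
According to a conjecture of Denef and Sargos \cite{DS}, this coefficient
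vanishes exactly when $\tau_0$ is unstable. The vanishing for unstable faces
was proved in \cite{DLS} and \cite{DNS}; see \cite{Hoo} for the $p$-adic case.
The converse was obtained in \cite{DNS}, over $\C$, for $n=3$ and for certain
compact faces, among them edges and facets.

Our main result, Theorem \ref{main} in Section \ref{order}, gives the exact
order. We attach to $\tau_0$ an integer $\delta\geq0$, its defect, which is
read off from the vertices of $\tau_0$ with coordinates $0$ and $1$. For every
non-degenerate complex $f$ with $s_0\notin\Z$, the pole of $Z(s)$ at $s_0$ has
order exactly
$$\kappa=\rho-\delta ,$$
and for integral $s_0$ it has order $\kappa+1$. For every non-degenerate real
$f$ we have $I(t)=O(t^{s_0}(\log t)^{\kappa-1})$, and for every Newton
polyhedron this estimate is attained by some $f$. The face $\tau_0$ need not be
compact, and the singularity need not be isolated.

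As a first application, we settle the complex stability conjecture
\cite[Conjecture 3]{DNS}. The correct criterion is $\delta=0$. The conjecture
is true for $n\leq4$, for $s_0>-2$, and for compact simplices. It is false in
every dimension $n\geq5$. As a second application, we show that the real
conjecture fails even when $\delta=0$ and $\rho=1$. In particular, we disprove
the combinatorial assertion \cite[Conjecture 2]{DNS}. We do not determine the
order for each individual real $f$: our examples show that it depends on the
coefficients of $f$, and not only on their signs.

We rely on a theorem of Davis, L\H{o}rincz and Yang \cite{DLY}, which
identifies the order of the largest non-trivial pole of $Z(s)$ with the
multiplicity of the largest root of the reduced Bernstein--Sato polynomial.
That this root is $s_0$ is classical for isolated non-degenerate singularities
\cite{SaiExp}; see \cite{Lee} for recent extensions. Our concern is its
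multiplicity. For isolated singularities, the multiplicity is in principle
encoded in the formulas for spectral pairs of Stapledon \cite{Stap} and of
Jung, Kim, Saito and Yoon \cite{JKSY}, which are alternating sums over faces.
We do not use these formulas. The defect has a combinatorial precedent in the
description of thin Gorenstein polytopes by Borger, Kretschmer and Nill
\cite{BKN}.

The paper is organized as follows. Section \ref{poly} introduces the defect,
and Section \ref{osc} collects known results on zeta functions. In Section
\ref{toric}, we prove that a certain toric intersection number is nonzero.
Section \ref{fam} compares the orders of poles in a family. In Section
\ref{low}, we turn the intersection number into a lower bound, by averaging
$I(t)$ over the coefficients of $f$. Section \ref{order} contains the main
theorem, and Sections \ref{cplx} and \ref{real} treat the complex and the real
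conjecture.

Throughout, $K$ is $\R$ or $\C$, $K_0=K\setminus\{0\}$ and $\R_+=[0,\infty)$.
We write $e_1,\ldots,e_n$ for the standard basis of $\R^n$, and $\one$ for
their sum. When its argument is a number, $\Gamma$ is the gamma function.

\section{Newton polyhedra: the defect}\label{poly}
Let $f\neq0$ be a $K$-analytic germ at $0\in K^n$, with $f(0)=0$ and
$df(0)=0$. Its Newton polyhedron $\Gamma$ is the convex hull of
$\operatorname{supp}(f)+\R_+^n$, and $\cA$ denotes the set of vertices of
$\Gamma$. For a face $\gamma$, let $f_\gamma$ be the sum of the terms of $f$
with exponent in $\gamma$. We call $f$ non-degenerate over $K$ if $f_\gamma$
has no critical point in $K_0^n$, for each compact face $\gamma$. Among the
germs with support in $\Gamma$, to have Newton polyhedron $\Gamma$ and to be
non-degenerate is an open condition on finitely many coefficients. Over $\C$
it is Zariski open, and a generic polynomial with support $\cA$ satisfies it
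\cite{Kou}.

We put
$$P=\{w\in\R_+^n\mid \langle w,a\rangle\geq1\text{ for }a\in\cA\},\qquad
\ell(v)=\min_{w\in P}\langle w,v\rangle\quad(v\in\R^n_+).$$
Then $\Gamma=\{\ell\geq1\}$ and $\ell(\one)=-s_0$. We write $\alpha=-s_0$. The
normal fan $\Sigma$ of $P$ subdivides $\R_+^n$, and $\ell$ is linear on its
cones. Let $\sigma(v)$ be the smallest cone of $\Sigma$ containing $v$. The
cone $\sigma=\sigma(\one)$ is the closed cone over $\tau_0$. It is generated by
the vertices of $\tau_0$ and the $e_j$ parallel to $\tau_0$, and
$\dim\sigma=n-\rho+1$.

A \emph{packing} is a set $B$ of vertices of $\tau_0$, possibly empty, such
that
$$v_B=\one-\sum_{a\in B}a$$
lies in $\sigma$. Then $\sigma(v_B)$ is the smallest face of $\sigma$
containing $v_B$. We define the \emph{defect} of $\tau_0$ by
$$\delta=\max_B\,\bigl(2|B|-\dim\sigma+\dim\sigma(v_B)\bigr),$$
where $B$ runs over all packings, and we put
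\begin{equation}\label{kappa}
\kappa=\rho-\delta=1+\min_B\,\bigl(n-\dim\sigma(v_B)-2|B|\bigr).
\end{equation}
The empty packing shows that $\delta\geq0$. The elements of a packing have
coordinates $0$ and $1$, and their supports are disjoint. Each support has at
least two elements, because $f$ is singular. All these coordinates vanish on
$\sigma(v_B)$, so $\kappa\geq1$.

If we replace $f$ by $f+x_{n+1}^2$, then $P$ becomes
$P\times[\frac12,\infty)$. Hence $s_0$ decreases by $\frac12$, while the
packings, $\rho$ and $\delta$ do not change. Non-degeneracy is preserved.

The face $\tau_0$ is \emph{unstable} over $K$ if there is an index $j$ with the
following properties: the $j$-th coordinate is at most $1$ on $\tau_0$, and not
identically $0$; and $f_\gamma$ has no zero in $K_0^n$, for each compact face
$\gamma$ of $\tau_0$ on which this coordinate equals $1$. Otherwise $\tau_0$ is
\emph{stable}. (If $\gamma$ is allowed to be any compact face of $\Gamma$ in
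this hyperplane, as in the wording of \cite{DNS}, more faces become stable, so
our counterexamples remain valid.)

\section{Oscillating integrals and local zeta functions}\label{osc}
Let $g$ be a nonzero $K$-analytic germ vanishing at a point $p$, and let
$\varphi$ be a test function supported near $p$. We consider the meromorphic
continuations of
$$Z(s)=\int|g|^{2s}\varphi\,dx\quad(K=\C),\qquad
Z_\pm(s)=\int g_\pm^s\varphi\,dx\quad(K=\R),$$
where $g_\pm=\max(\pm g,0)$. Fix $s_0=-\alpha<0$ with $s_0\notin\Z$. We denote
by $o_K(g,p)$ the smallest $r\geq0$ such that these functions have a pole of
order at most $r$ at $s_0$, for all $\varphi$ supported in some fixed
neighbourhood of $p$.

In the real case, the oscillating integral with phase $g$ has an asymptotic
expansion in terms $t^q(\log t)^i$; see \cite[Chapter 7]{AGV}. Suppose that
$Z_\pm$ have poles of order at most $r$ at $s_0$, and let $\mu_\pm$ be the
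coefficients of $(s-s_0)^{-r}$. Then no term $t^{s_0}(\log t)^i$ with $i\geq r$
occurs. If $r\geq1$, the coefficient of $t^{s_0}(\log t)^{r-1}$ is
\begin{equation}\label{mellin}
\frac{\Gamma(-s_0)}{(r-1)!}\bigl(\mu_+e^{-i\pi s_0/2}+\mu_-e^{i\pi s_0/2}\bigr).
\end{equation}
For real $\varphi$, it vanishes only if $\mu_+=\mu_-=0$. For a non-degenerate
$f$, and $s_0$ as in Section \ref{poly}, no term with $q>s_0$ occurs
\cite{Var}.

Let $b_g(s)=(s+1)\tilde b_g(s)$ be the Bernstein--Sato polynomial of the
(complexified) germ $g$. We say that $g$ satisfies $\Rt(\alpha,r)$ if
$\tilde b_g$ has no root greater than $-\alpha$, and vanishes to order at most
$r$ at $-\alpha$. We will use three facts.

\medskip\noindent
(A) \emph{If $\alpha\notin\Z$ and $g$ satisfies $\Rt(\alpha,r)$ at $p$, then
$o_K(g,p)\leq r$.} Indeed, by the functional equation,
$b_g(s)b_g(s+1)\cdots b_g(s+j-1)$ times $|g|^{2s}$, resp. $g_\pm^s$, is
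obtained by applying a differential operator to $g^j|g|^{2s}$, resp.
$g_\pm^{s+j}$. For large $j$ the latter are holomorphic near $s_0$.

\medskip\noindent
(B) (\cite[Theorem 1.1 and the comments following it]{DLY}) \emph{If $g$ is
singular at $p$, the largest root of $\tilde b_g$ is the largest pole of the
distribution $Z(s)/\Gamma(s+1)$ near $p$, and its multiplicity is the order of
this pole. This order is attained for every $\varphi\geq0$ with
$\varphi(p)>0$.}

\medskip\noindent
(C) (\cite[Theorem 0.8]{SaiMic}) \emph{Let $g$ and $g'$ be germs in disjoint
sets of variables, with $g'$ quasi-homogeneous. The roots of $\tilde b_{g+g'}$
are the sums of a root of $\tilde b_g$ and a root of $\tilde b_{g'}$. The
multiplicity of such a root is the maximum of $m+m'-1$ over all ways to write
it as a sum, where $m$ and $m'$ are the multiplicities of the summands.} We
need this only for $g'=y^2$, where $\tilde b_{g'}=s+\frac12$, and for
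$g'=y_1\cdots y_m$ with $m\geq2$, where $\tilde b_{g'}=(s+1)^{m-1}$.

\medskip
Let $f$ be non-degenerate over $\C$, with $s_0\notin\Z$. A toric resolution
shows that the poles of $Z(s)$ greater than $s_0$ are simple poles at negative
integers, and that $o_\C(f,0)\leq\rho$; see \cite[Section 8]{DNS}. By (A) and
(B),
\begin{equation}\label{equiv}
f\text{ satisfies }\Rt(\alpha,r)\iff o_\C(f,0)\leq r .
\end{equation}
In particular, $f$ satisfies $\Rt(\alpha,\rho)$.

\section{Toric varieties}\label{toric}
Put $\cE=\{e_1,\ldots,e_n\}$ and $\hat\cA=\cA\cup\cE$. For
$h\in\R^{\hat\cA}$, we define
$$P(h)=\{w\in\R^n\mid\langle w,a\rangle\geq h_a\text{ for }a\in\hat\cA\},\qquad
\ell_h(v)=\min_{w\in P(h)}\langle w,v\rangle .$$
Each minimal linear relation $\sum\lambda_aa=0$ in $\hat\cA$ defines a
hyperplane $\sum\lambda_ah_a=0$. The components of the complement of these
hyperplanes are called chambers. On a chamber, $P(h)$ is simple and its normal
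fan is constant. We identify a cone of this fan with its generators, that is,
with the set of $a\in\hat\cA$ for which $\langle w,a\rangle=h_a$ on the
corresponding face.

Let $h^0$ and $h^1$ be the characteristic functions of $\cA$ and $\cE$, so that
$P=P(h^0)$, and choose $h^2$ in any chamber. Let $\cC$ be the chamber that
contains $Lh^0+Mh^1+h^2$ for $L\gg M\gg1$, and let $\cT$ be its fan. For $h$ in
the closure of $\cC$, the function $\ell_h$ is linear on each cone of $\cT$,
with value $h_a$ on a generator $a$. This applies to $h^0$, so $\cT$ refines
$\Sigma$. It also applies to $h^0+\varepsilon h^1$ for small $\varepsilon>0$.

Let $\Delta\in\cT$ be the cone containing $\one$ in its relative interior, and
write
$$\one=\sum_{a\in\Delta}\gamma_aa,\qquad 0<\gamma_a\leq1 .$$
We put $\Delta_1=\{a\in\Delta\cap\cA\mid\gamma_a=1\}$, $k=|\Delta_1|$ and
$\Delta_0=\Delta\setminus\Delta_1$. Since $\Delta\subset\sigma$, every subset
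of $\Delta_1$ is a packing. Let $S\subset\{1,\ldots,n\}$ be the union of the
supports of the elements of $\Delta_1$. Then
$v_0=\sum_{a\in\Delta_0}\gamma_aa$ is the characteristic vector of the
complement of $S$. The \emph{link} consists of the sets $E$, disjoint from
$\Delta_0$, with $\Delta_0\cup E\in\cT$. We say that $E$ \emph{covers} an index
$j$ if $a_j>0$ for some $a\in E$.

\begin{lemma}\label{cover}
If $E$ belongs to the link, covers $S$, and has at most $k$ elements, then
$E=\Delta_1$.
\end{lemma}
\begin{proof}
Take $h=h^0+\varepsilon h^1$ with $\varepsilon>0$ small. The points of $P(h)$
have coordinates at least $\varepsilon$, so $\ell_h$ is strictly increasing in
each variable. The coordinates of $v=v_0+\sum_{a\in E}a$ are at least $1$,
while
$$\ell_h(v)\leq\ell_h(v_0)+|E|\leq\ell_h(v_0)+k=\ell_h(\one).$$
Hence $v=\one$. Since $v$ lies in the relative interior of $\Delta_0\cup E$,
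this cone is $\Delta$.
\end{proof}

For arbitrary $h$, let $\vol(h)$ be the $(n-|\Delta|)$-dimensional volume of
the compact set
$$\{w\in P(h)\mid\langle w,a\rangle=h_a\text{ for }a\in\Delta\}.$$
On each chamber, $\vol$ is a homogeneous polynomial of degree $n-|\Delta|$. Let
$p$ be this polynomial for the chamber $\cC$. We write $\partial_a$ for
$\partial/\partial h_a$, and $\partial_{h^0}$ for the derivative in the
direction $h^0$.

\begin{prop}\label{inter}
There is an integer $r\geq\kappa-1$ such that the polynomial
$\partial_{h^0}^{\,r}\prod_{a\in\Delta_1}\partial_a\,p$ is nonzero.
\end{prop}

The proof is in the spirit of the theory of local $h$-vectors \cite{Stan}, and
of the study of intersection forms by de Cataldo and Migliorini \cite{dCM}. We
use Saito's direct image theorem \cite[Th\'eor\`eme 5.3.1]{SaiMHP}, omitting
Tate twists. Let $q:X\to Y$ be a projective morphism of complex varieties, $A$
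a relatively ample class, and $\cM$ a polarized Hodge module on $X$. Then
$q_*\cM\cong\bigoplus_i\cH^i[-i]$, with $\cH^i$ a pure Hodge module, and
$A^m:\cH^{-m}\to\cH^m$ is an isomorphism for $m\geq0$. The primitive part of
$\cH^{-m}$ is polarized, up to sign, by the form obtained from $A^m$ and the
polarization of $\cM$. It is an orthogonal sum of modules with strict support.

A polarization induces a pairing $\langle\,,\rangle$ between $H_c^{-e}(X,\cM)$
and $H_c^{e}(X,\cM)$. We call a class $z\in H_c^{-e}(X,\cM)$ \emph{lowest} if
it is a basis of this space and all groups of lower degree vanish.

\begin{lemma}\label{descent}
Let $z\in H_c^{-e}(X,\cM)$ be lowest. There are an integer $m\geq0$, a summand
$\cM'$ with strict support of the primitive part of $\cH^{-m}$, and a lowest
class $z'\in H_c^{m-e}(Y,\cM')$, such that
$$\langle z,A^m\xi z\rangle=\pm\langle z',\xi z'\rangle\qquad
\text{for all }\xi\in H^{2e-2m}(Y).$$
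\end{lemma}
\begin{proof}
The complex $q_*\cM$ is a direct sum of blocks
$\cM'[m]\oplus\cM'[m-2]\oplus\cdots\oplus\cM'[-m]$, with $\cM'$ as in the
statement. Exactly one term contributes to $H_c^{-e}$. It is the first term of
its block, since otherwise $H_c^{-e-2}\neq0$. So $z$ comes from the perverse
truncation ${}^p\tau_{\leq-m}q_*\cM$, and its image $z'$ in the cohomology of
$\cH^{-m}$ is a lowest class for $\cM'$. The class $A^m\xi z$ comes from
${}^p\tau_{\leq m}q_*\cM$, and has image $A^m\xi z'$ in the cohomology of
$\cH^m$. The dual of ${}^p\tau_{\leq m}q_*\cM$ lies in perverse degrees at
least $-m$. Hence the pairing between the two truncations factors through
$\cH^{-m}$ and $\cH^m$, and the formula follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inter}]
Let $X_\cT\to X_\Sigma\to\C^n$ be the projective morphisms of complex toric
varieties defined by our fans. We write $V(\cdot)$ for the closure of the orbit
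attached to a cone. These morphisms restrict to
$$X=V(\Delta_0)\xrightarrow{\ \pi\ }Y=V(\sigma(v_0))\xrightarrow{\ q\ }\C^S .$$
Put $d=\dim X$. The orbit closures in $X$ are the varieties
$X_E=V(\Delta_0\cup E)$, for $E$ in the link. Each $X_E$ is a rational homology
manifold of codimension $|E|$. The maps $\pi$ and $q\pi$ are toric fibrations.
Therefore the direct images of $\Q_X$ are sums of shifted intersection
complexes of orbit closures, with constant coefficients \cite{dCMM}.

The torus action contracts $\C^S$ to the origin, so $X_E$ has the same homology
as its fibre over $0$. This fibre is the union of the $X_{E'}$ for which
$E'\supset E$ covers $S$. Poincar\'e duality gives
\begin{equation}\label{core}
H^j_c(X_E)\neq0\ \Longrightarrow\ \text{some }E'\supset E\text{ covers }S,
\text{ with }|E'\setminus E|\leq j/2 .
\end{equation}
By Lemma \ref{cover}, $V(\Delta)$ is the only component of the fibre of $X$
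over $0$ with codimension at most $k$. So its class $z\in H_c^{2k}(X)$ is a
lowest class for $\Q_X[d]$, with $e=d-2k$.

For $a\in\hat\cA$, let $D_a$ be the $\Q$-divisor on $X_\cT$ whose piecewise
linear function is $1$ on the generator $a$ and $0$ on the other generators. We
put $D_a=0$ if $a$ is not a generator of $\cT$. Let $D(h)=-\sum h_aD_a$. For
rational $h\in\cC$ the class $A=D(h)$ is ample, and $D(h^0)$ is the pull-back
of an ample class $\Lambda$ on $X_\Sigma$. The polynomial $p(h)$ is a positive
multiple of $\int_{V(\Delta)}D(h)^{d-k}$; see \cite[Section 5.3]{Ful}. The
image of $z$ in $H^{2k}(X)$ is a positive multiple of
$\prod_{a\in\Delta_1}D_a$. It therefore suffices to find $m\geq0$ and
$r\geq\kappa-1$, with $m+r=e$, such that
$\langle z,A^m\Lambda^rz\rangle\neq0$.

Apply Lemma \ref{descent} to $\pi$ and $A$. We obtain $m\geq0$, and a lowest
class $z'\in H_c^{-r}(Y,\cM')$ with $r=e-m$. Here $\cM'$ is the intersection
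complex of some $V(\tau)$, $\tau\in\Sigma$. Apply the lemma again, to $q$,
$\Lambda$ and $\cM'$. We obtain $m'\geq0$, and a lowest class
$z''\in H_c^{m'-r}(\C^S,\cM'')$. Here $\cM''=\Q_{\C^T}[\,|T|\,]$ for some
$T\subset S$, and hence $|T|=m'-r$.

We first show that $T$ is empty. By the hard Lefschetz theorem,
$\cM''[-m-m']$ is a summand of $(q\pi)_*\Q_X[d]$. So the fibre of $q\pi$ over a
general point of $\C^T$ has cohomology in degree $d+m+m'-|T|=2d-2k$, and its
dimension is at least $d-k$. Consequently some $X_E$ with $|E|\leq k-|T|$ maps
onto $\C^T$. The indices in $S$ covered by $E$ are then exactly those outside
$T$. By adding at most $|T|$ generators of a maximal cone containing
$\Delta_0\cup E$, we can cover $S$. Lemma \ref{cover} gives $E\subset\Delta_1$,
and $|\Delta_1\setminus E|\geq|T|$. The elements of $\Delta_1\setminus E$ have
disjoint supports in $T$, each of size at least $2$. Thus $|T|\geq2|T|$, and
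$T=\emptyset$.

It follows that $r=m'\geq0$, and that $\cM''$ is a polarized Hodge structure of
dimension one. Hence
$$\langle z,A^m\Lambda^rz\rangle=\pm\langle z',\Lambda^rz'\rangle
=\pm\langle z'',z''\rangle\neq0 .$$

It remains to estimate $r$. Put $d_\tau=\dim V(\tau)=n-\dim\tau$. Since
$\cM'[-m]$ is a summand of $\pi_*\Q_X[d]$, the fibre of $\pi$ over a general
point of $V(\tau)$ has cohomology in degree $d+m-d_\tau$. So some $X_E$ with
$$|E|\leq(d-m-d_\tau)/2$$
maps onto $V(\tau)$. By the decomposition theorem, $\cM'[-d_\tau]$ is a summand
of $\pi_*\Q_{X_E}$, and therefore $H_c^{d_\tau-r}(X_E)\neq0$. By (\ref{core}),
some $E'\supset E$ covers $S$, with
$$|E'\setminus E|\leq(d_\tau-r)/2 .$$
These two bounds add up to $k$. By Lemma \ref{cover}, $E'=\Delta_1$, and both
are equalities. Now $B=\Delta_1\setminus E$ is a packing, and $v_B$ lies in the
relative interior of $\Delta_0\cup E$. Hence $\sigma(v_B)=\tau$, and
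$$r=n-\dim\sigma(v_B)-2|B|\geq\kappa-1$$
by (\ref{kappa}).
\end{proof}

\section{Families of phase functions}\label{fam}
In this section $\alpha=-s_0$ is not an integer. The first proposition refines
the restriction theorem for the minimal exponent \cite[Theorem E]{MP} by taking
the multiplicity into account. Its proof adds weights to the usual approach to
restriction theorems; compare \cite{SY}.

\begin{prop}\label{restr}
Let $\Phi(x,u)$ be a holomorphic germ at $0\in\C^n\times\C$, with $\Phi(0)=0$.
Suppose that $g=\Phi(\cdot,0)$ is nonzero and satisfies $\Rt(\alpha,r)$ at $0$.
Then $\Phi$ satisfies $\Rt(\alpha,r)$ at all its zeros near the origin with
$u\neq0$.
\end{prop}
\begin{proof}
Write $\alpha=j+\beta$, with $j\in\N$ and $0<\beta<1$. Let
$\cB=\cO[\partial_t]$ be the direct image of $\cO$ under the graph embedding of
$\Phi$. It carries the Hodge filtration $F$ by the order in $\partial_t$, and
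the Kashiwara--Malgrange filtration $V$. The operator $N=\partial_tt-\beta$ is
nilpotent on $\cM=\gr_V^\beta\cB$. By \cite[Section 2]{DLY}, the $b$-function
of the section $\partial_t^j$ is $(s+1)\tilde b_\Phi(s-j)$. Moreover,
$\Rt(\alpha,r)$ holds if and only if $\partial_t^j\in V^\beta\cB$ and $N^r$
kills the class of $\partial_t^j$ in $\cM$. The same applies to $g$.

Let $\iota:H\to\C^{n+1}$ be the inclusion of $H=\{u=0\}$, and consider the
exact sequence of mixed Hodge modules
$$0\to\cO\to\cO(*H)\to\iota_*\cO_H(-1)\to0 .$$
The graph embedding gives a sequence $0\to\cB\to\cB'\to\cB''\to0$, which is
bistrict for $F$ and $V$. Applying $\gr_V^\beta$ gives an exact sequence
$0\to\cM\to\cM'\to\cM''\to0$ of eigenspaces in the mixed Hodge modules of
nearby cycles \cite[Section 2]{SaiMHM}. All constructions below respect the
decomposition into eigenspaces.

Recall that $u^{-1}\in F_0\cO(*H)$. By the hypothesis on $g$, the class of
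$u^{-1}\partial_t^i$ lies in $F_iV^\beta\cB''$ for $i\leq j$. By bistrictness,
there is $v_i\in F_i\cB$ with $u^{-1}\partial_t^i+v_i\in V^\beta\cB'$.
Multiplying by $u$, we get $\partial_t^i+uv_i\in V^\beta\cB$. The coefficient
of $\partial_t^i$ in this section is a unit. By induction on $i$, we find that
$F_j\cB\subset V^\beta\cB$, and then that
$u^{-1}\partial_t^j\in V^\beta\cB'$. In particular $\tilde b_\Phi$ has no root
greater than $-\alpha$, so $F_{j-1}\cB\subset V^1\cB$. Let $z\in\cM$ and
$z'\in\cM'$ be the classes of $\partial_t^j$ and $u^{-1}\partial_t^j$. We have
$$F_{j-1}\cM=0,\qquad F_j\cM=\cO z,\qquad z'\in F_j\cM',\qquad uz'=z .$$

The modules $\cO$ and $\iota_*\cO_H(-1)$ are pure of weights $n+1$ and $n+2$.
So the weight filtrations $W$ of $\cM$ and $\cM''$ are the monodromy
filtrations of $N$, centred at $n$ and $n+1$. By hypothesis, the image of $z'$
in $\cM''$ is killed by $N^r$. Hence it lies in $W_{n+r}\cM''$.

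Put $\cQ=\cM/W_{n+r-1}\cM$. Since $\cM'=\cM$ outside $H$, there is a morphism
$\cM'\to\cQ(*H)$. It induces a morphism from $\cM''$ to the cokernel
$\iota_*\cH^1\iota^!\cQ$ of $\cQ\to\cQ(*H)$. The weights of $\cQ$ are at least
$n+r$, so those of this cokernel are at least $n+r+1$
\cite[Proposition 2.26]{SaiMHM}. Therefore the image of $z'$ in $\cQ(*H)$ comes
from $\cQ$, and by strictness it comes from $F_j\cQ=\cO z$. Thus $z'=cuz'$ in
$\cQ(*H)$, for a holomorphic germ $c$. This forces $z'=0$ in $\cQ(*H)$, so that
$z\in W_{n+r-1}\cM$ outside $H$.

Finally, the monodromy filtration satisfies
$W_{n+r-1}=\ker N^r+NW_{n+r+1}$. By strictness,
$$F_jW_{n+r-1}\cM=F_j\ker N^r+NF_{j-1}W_{n+r+1}\cM=F_j\ker N^r .$$
Hence $N^rz=0$ outside $H$.
\end{proof}

\begin{prop}\label{const}
Let $U\subset K^m$ be open and connected, and let $\Phi(x,u)=f_u(x)$ be
$K$-analytic near $\{0\}\times U$. Suppose that every $f_u$ has Newton
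polyhedron $\Gamma$ and is non-degenerate over $K$. Then, for each $u_0\in U$,
$$o_K(\Phi,(0,u_0))=\max_{u\in U}\,o_K(f_u,0).$$
\end{prop}
\begin{proof}
Let $\pi$ be a toric resolution subordinate to $\Gamma$. Near a point
$(y^0,u^0)$ of $\pi^{-1}(0)\times U$, we can write $\Phi\circ\pi$ as a monomial
in the toric coordinates vanishing at $y^0$, times a function $G(y,u)$. By
non-degeneracy, either $G$ is a unit, or $\partial G/\partial y_l\neq0$ for
some $l$ with $y_l^0\neq0$; see \cite[Section 5]{DNS}. In the second case we
replace the coordinate $y_l$ by $G$. In the resulting coordinates $(y',u)$,
both $\Phi\circ\pi$ and the Jacobian of $\pi$ are monomials in $y'$, up to
units.

Let $\mu$ be a Laurent coefficient at $s_0$ of the distribution $|\Phi|^{2s}$,
resp. $\Phi^s_\pm$. It is the direct image under $\pi\times\mathrm{id}$ of a
distribution that is locally a finite sum of real analytic functions times
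distributions in $y'$ alone. This has two consequences, which hold for $u$ in a
given closed ball of $U$ and $x$ in a fixed neighbourhood of $0$.

First, $\mu$ is a continuous family of distributions $\mu(u)$ in $x$, and
$\mu(u)$ is the corresponding Laurent coefficient for $f_u$. In particular
$o_K(f_u,0)\leq o_K(\Phi,(0,u))$.

Second, the analytic wave front set of the distribution upstairs annihilates
the coordinate directions $\partial/\partial u_i$ of the system $(y',u)$. In
the coordinates $(y,u)$, these have the form
$\partial_{u_i}+c_iy_l\partial_{y_l}$, with $c_i$ bounded. The image of
$y_l\partial_{y_l}$ under $\pi$ is a constant linear combination of the
$x_j\partial_{x_j}$. By the rule for proper direct images
\cite[Section 8.5]{Hor}, there is a constant $C$ such that
\begin{equation}\label{wf}
(x,u;\xi,\eta)\in WF_A(\mu)\ \Longrightarrow\ |\eta|\leq C|x||\xi| .
\end{equation}

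Suppose that our ball has centre $u_1$ and radius $R$, and that $\mu$ vanishes
near $(0,u_1)$. For $\lambda>2C$ and small $\varepsilon>0$, put
$$\phi(x,u)=e^{-\lambda|u-u_1|}-|x|^2/\varepsilon^2 .$$
We claim that $\mu$ vanishes where $\phi>e^{-\lambda R}$. If not, $\phi$
attains its maximum on the support of $\mu$ at a point of this relatively
compact region. There $|x|<\varepsilon$, and so $u\neq u_1$. By Holmgren's
theorem in the form \cite[Theorem 8.5.6]{Hor}, the covector
$(\xi,\eta)=d\phi$ at this point belongs to $WF_A(\mu)$. But
$$|x||\xi|=2|x|^2/\varepsilon^2<2e^{-\lambda|u-u_1|}=2|\eta|/\lambda ,$$
which contradicts (\ref{wf}). So $\mu$ vanishes near $(0,u)$ whenever
$|u-u_1|<R$. Since $U$ is connected, $o_K(\Phi,(0,u))$ is independent of $u$.

Finally, suppose that each $\mu(u)$ vanishes near $x=0$. The closed sets
$\{u\mid\mu(u)=0\text{ for }|x|<1/i\}$, for large $i$, cover our ball. By
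Baire's theorem one of them has an interior point $u_1$. Then $\mu$ vanishes
near $(0,u_1)$. This gives the remaining inequality.
\end{proof}

\begin{corollary}\label{spec}
Let $f$ be non-degenerate over $\C$, with Newton polyhedron $\Gamma$. If some
nonzero germ $g$ with support in $\Gamma$ satisfies $\Rt(\alpha,r)$, then so
does $f$.
\end{corollary}
\begin{proof}
Put $\Phi=(1-u)g+uf$. The set $U$ of $u\in\C$ for which $\Phi(\cdot,u)$ has
Newton polyhedron $\Gamma$ and is non-degenerate contains $1$, and has finite
complement. By Proposition \ref{restr} and (A), $o_\C(\Phi,(0,u))\leq r$ for
small $u\neq0$. Proposition \ref{const} gives $o_\C(f,0)\leq r$, and we
conclude by (\ref{equiv}).
\end{proof}

\section{A lower bound}\label{low}
We now average $I(t)$ over a set of coefficients that lies far out in the
direction of the triangulation $\cT$. Degenerations of this kind are familiar
from Viro's patchworking and from \cite{GKZ}.

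\begin{prop}\label{lower}
Suppose that $s_0\notin\Z$. There is a real polynomial $f$ with support $\cA$,
non-degenerate over $\C$, such that $o_\R(f,0)\geq\kappa$.
\end{prop}
\begin{proof}
We use the notation of Section \ref{toric}, with $r$ as in Proposition
\ref{inter}. For $H>0$, and $c$ in the set
$U=\{c\in\R^\cA\mid\frac12<|c_a|<3\}$, put
$$\Phi(x,c)=f_c(x)=\sum_{a\in\cA}c_ae^{Hh^2_a}x^a .$$
Moving $h^2$ inside its chamber does not change $\cC$. So we may assume that
the polynomial of Proposition \ref{inter} is nonzero at $h^2$, and that the
coordinates of $h^2$ are linearly independent over $\Q$. The degenerate
polynomials with support $\cA$ lie on a hypersurface in $\C^\cA$. For large
$H$, a single monomial of its equation dominates at all the $f_c$. Hence all
the $f_c$ are then non-degenerate over $\C$.

Let $\theta\geq0$ be an even test function on $\R$, with integral $1$ and
support in $1\leq|c|\leq2$. Let $\psi(x)=\int e^{icx}\theta(c)\,dc$. This is an
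even Schwartz function with $\psi(0)=1$, and
\begin{equation}\label{psi}
\int_0^\infty\psi(x)x^{\gamma-1}dx=
\Gamma(\gamma)\cos\frac{\pi\gamma}{2}\int\theta(c)|c|^{-\gamma}dc
\qquad(\gamma>0).
\end{equation}
Let $\chi\geq0$ be an even test function with $\chi(0)=1$. We put
$\psi_a=\psi$ for $a\in\cA$, and $\psi_a=\chi$ for $a\in\cE$. For $t=e^L$ and
$h=Lh^0+Mh^1+Hh^2$, we have
\begin{equation}\label{avg}
G:=\int_{\R^n}\prod_{a\in\hat\cA}\psi_a(e^{h_a}x^a)\,dx
=\iint e^{it\Phi(x,c)}\varphi_M(x)\prod_{a\in\cA}\theta(c_a)\,dx\,dc ,
\end{equation}
where $\varphi_M(x)=\prod_j\chi(e^{h_{e_j}}x_j)$. The amplitude $\varphi_M$
does not depend on $t$, and its support shrinks to the origin as
$M\to\infty$.

To compute $G$, we restrict to the positive orthant, by parity, and substitute
$x_j=e^{-w_j}$. Define
$$\omega_a(v)=e^{-\gamma_av}\psi_a(e^{-v})\quad(a\in\Delta),\qquad
\omega_a(v)=\frac{d}{dv}\psi_a(e^{-v})\quad(a\notin\Delta).$$
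These functions decay exponentially in both directions. For $a\in\Delta$, we
take $v_a=\langle w,a\rangle-h_a$ as a new variable; then
$\langle w,\one\rangle=\sum_{a\in\Delta}\gamma_a(h_a+v_a)$. For
$a\notin\Delta$, we write the factor $\psi_a$ as the integral of
$\omega_a(v_a)$ over $v_a\leq\langle w,a\rangle-h_a$. With
$\omega(v)=\prod_a\omega_a(v_a)$ and a constant $C>0$, Fubini's theorem yields
\begin{equation}\label{conv}
G=C\exp\Bigl(-\sum_{a\in\Delta}\gamma_ah_a\Bigr)
\int_{\R^{\hat\cA}}\vol(h+v)\,\omega(v)\,dv .
\end{equation}
Since $\sum\gamma_ah_a^0=\ell(\one)=-s_0$, the exponential is $t^{s_0}$ times a
positive number independent of $t$.

We study the integral in (\ref{conv}) by letting $L$, $M$ and $H$ tend to
infinity, in this order. For $h'$ in a chamber and $L\geq C'(1+|h'|)$, the
chamber containing $Lh^0+h'$ does not depend on $L$. So there
$\vol(Lh^0+h')=\sum_i\vol_i(h')L^i$, where $\vol_i$ is a polynomial on each
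chamber. Since $\vol$ and $\vol_i$ grow polynomially and $\omega$ decays
exponentially, the integral equals
$$\sum_iW_i(M,H)L^i+o(1),\qquad
W_i(M,H)=\int\vol_i(Mh^1+Hh^2+v)\,\omega(v)\,dv ,$$
as $L\to\infty$. In the same way, as $M\to\infty$, the function $W_r(M,H)$ is a
polynomial in $M$ plus $o(1)$. The constant term of this polynomial is
$$W(H)=\int\vol_{r,0}(Hh^2+v)\,\omega(v)\,dv ,$$
where $\vol_{r,0}$ is again a polynomial on each chamber. By the definition of
$\cC$, it equals $p_r=\partial_{h^0}^{\,r}p/r!$ on the chamber of $h^2$.
Therefore
$$W(H)=\int p_r(Hh^2+v)\,\omega(v)\,dv+o(1)\qquad(H\to\infty).$$

We expand $p_r$ in powers of $v$. For $a\notin\Delta$ we have
$\int\omega_a=1$. For $a\in\Delta_0$ we have $\int\omega_a>0$: this is clear if
$a\in\cE$, and follows from (\ref{psi}) and $\gamma_a<1$ if $a\in\cA$. For
$a\in\Delta_1$, the simple zero of (\ref{psi}) at $\gamma=1$ gives
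$\int\omega_a=0$ and $\int v\,\omega_a(v)\,dv\neq0$. So the last integral is a
polynomial in $H$, whose leading term is a nonzero constant times
$(\prod_{a\in\Delta_1}\partial_a\,p_r)(Hh^2)$. By our choice of $h^2$, we can
fix a large $H$ with $W(H)\neq0$. Then $W_r(M,H)\neq0$ for all large $M$.

Thus the term $t^{s_0}(\log t)^r$ occurs in the expansion of the oscillating
integral (\ref{avg}), for all large $M$. Suppose that $o_\R(f_c,0)\leq r$ for
all $c\in U$. Proposition \ref{const}, applied to each component of $U$, gives
$o_\R(\Phi,(0,c))\leq r$ for all $c\in U$. By compactness, $\Phi_\pm^s$ then
has a pole of order at most $r$ on a neighbourhood of the support of the
amplitude in (\ref{avg}), once $M$ is large. By Section \ref{osc}, the term
$t^{s_0}(\log t)^r$ cannot occur, a contradiction. So
$o_\R(f_c,0)\geq r+1\geq\kappa$ for some $c$.
\end{proof}

\section{The order of the pole}\label{order}
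\begin{theorem}\label{main}
Let $\Gamma$ be the Newton polyhedron of a nonzero germ that vanishes at the
origin and is singular there. Let $\kappa=\rho-\delta$ be as in
\textup{(\ref{kappa})}.
\begin{itemize}
\item[(a)] Let $f$ be a complex germ with Newton polyhedron $\Gamma$,
non-degenerate over $\C$. Then $s_0$ is the largest root of $\tilde b_f$, and
its multiplicity is $\kappa$. If $\varphi\geq0$ has sufficiently small support
and $\varphi(0)>0$, the pole of $Z(s)$ at $s_0$ has order exactly $\kappa$ if
$s_0\notin\Z$, and exactly $\kappa+1$ if $s_0\in\Z$.
\item[(b)] Let $f$ be a real germ with Newton polyhedron $\Gamma$,
non-degenerate over $\R$. If $\varphi$ has sufficiently small support, then
$$I(t)=O\bigl(t^{s_0}(\log t)^{\kappa-1}\bigr)\qquad(t\to+\infty).$$
\item[(c)] There is a real polynomial $f$ with Newton polyhedron $\Gamma$,
non-degenerate over $\C$, such that every neighbourhood of the origin supports
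a test function $\varphi$ with $I(t)\sim c\,t^{s_0}(\log t)^{\kappa-1}$ and
$c\neq0$.
\end{itemize}
\end{theorem}
\begin{proof}
Assume first that $s_0\notin\Z$, and let $f_1$ be the polynomial of Proposition
\ref{lower}.

(a) Choose a packing $B$ that attains the minimum in (\ref{kappa}). Let $S$ be
the union of the supports of its elements, and let $\bar f$ be the germ in
$n-|S|$ variables obtained from $f$ by setting $x_j=0$ for $j\in S$. The
function $\ell$ and the fan $\Sigma$ of $\bar f$ are the restrictions of those
of $f$, and its diagonal vector is $v_B$. Since $\ell$ is linear on $\sigma$,
we have $\ell(v_B)=\alpha-|B|\notin\Z$. In particular $\bar f\neq0$. The germ
$\bar f$ is singular and non-degenerate, so it satisfies
$\Rt(\alpha-|B|,\bar\rho)$, with
$$\bar\rho=n-|S|-\dim\sigma(v_B)+1 .$$
Now consider $g=\bar f+\sum_{a\in B}x^a$. The monomials $x^a$ are products of
distinct variables, disjoint from each other and from those of $\bar f$. By
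(C), $g$ satisfies $\Rt(\alpha,\bar\rho+|S|-2|B|)$, which is
$\Rt(\alpha,\kappa)$. The support of $g$ lies in $\Gamma$, so $f$ satisfies
$\Rt(\alpha,\kappa)$ by Corollary \ref{spec}.

If $f$ satisfied $\Rt(\alpha,\kappa-1)$, then so would $f_1$, by the same
corollary. By (A), this contradicts $o_\R(f_1,0)\geq\kappa$. This proves the
assertion on $\tilde b_f$, and the assertion on $Z(s)$ follows from (B).

(b) Put $\Phi=f+uf_1$. For $u$ in a small real interval around $0$, the germ
$\Phi(\cdot,u)$ has Newton polyhedron $\Gamma$ and is non-degenerate over $\R$.
For all but finitely many $u$ it is non-degenerate over $\C$; choose such a
value $u_0$ in the interval. By part (a), Proposition \ref{restr} and (A), we
have $o_\R(\Phi,(0,u))\leq\kappa$ for real $u\neq u_0$ close to $u_0$.
Proposition \ref{const} gives $o_\R(f,0)\leq\kappa$, and the estimate follows
from Section \ref{osc}.

(c) We now know that $o_\R(f_1,0)=\kappa$. Take $f=f_1$ and apply
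(\ref{mellin}).

If $s_0\in\Z$, we apply what precedes to the polyhedron of $f+y^2$, which has
the same $\kappa$. By (C), $\tilde b_{f+y^2}(s)=\tilde b_f(s+\frac12)$. This
gives (a); the additional order in $Z(s)$ comes from the factor $\Gamma(s+1)$
in (B). For an amplitude $\varphi(x)\chi(y)$, the oscillating integral of
$f\pm y^2$ is $I(t)$ times $\int e^{\pm ity^2}\chi(y)\,dy$. The second factor
is $O(t^{-1/2})$, and it is asymptotic to a nonzero multiple of $t^{-1/2}$ if
$\chi(0)\neq0$. This gives (b). For (c), Proposition \ref{lower} provides a
polynomial that we may write as $f\pm y^2$, after rescaling $y$. Its leading
coefficient is a distribution whose support contains the origin. So this
coefficient is nonzero on some product $\varphi(x)\chi(y)$ with arbitrarily
small support, and (c) follows for $f$ and $\varphi$.
\end{proof}

\textbf{Remark.} Let $\tau_0$ be compact and $s_0\notin\Z$. Theorem \ref{main}
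says that the complex principal value integral of \cite[Theorem 4]{DNS} is
nonzero if and only if $\delta=0$. The real coefficient $\mu(\varphi)$ of
$t^{s_0}(\log t)^{\rho-1}$ vanishes for all non-degenerate $f$ with Newton
polyhedron $\Gamma$, and all $\varphi$ with small support, if and only if
$\delta>0$.

\section{The complex stability conjecture}\label{cplx}
The conjecture asserts that, for $s_0\notin\Z$, the pole of $Z(s)$ at $s_0$ has
order $\rho$ if and only if $\tau_0$ is stable over $\C$. As in
\cite[Section 8]{DNS}, we take $\varphi\geq0$ and $\varphi(0)>0$. The next
lemma shows that instability detects exactly the packings with one element.

\begin{lemma}\label{unst}
The face $\tau_0$ is unstable over $\C$ if and only if there is a packing
$B=\{a\}$ with $\dim\sigma(v_B)\geq\dim\sigma-1$. In that case $\delta>0$.
\end{lemma}
\begin{proof}
A polynomial with at least two terms has a zero in $\C_0^n$. So instability
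with respect to $j$ means that $\tau_0$ is not parallel to $e_j$, that it has
exactly one vertex $a$ with $a_j\neq0$, and that $a_j=1$. Suppose this is the
case, and write $\one$ as a combination of all generators of $\sigma$ with
positive coefficients. The coefficient of $a$ must be $1$. Hence $\{a\}$ is a
packing, and $\sigma(\one-a)$ contains all the other generators.

Conversely, let $B=\{a\}$ be as in the statement, and let $S$ be the support of
$a$. The span of $\sigma$ is generated by $a$ and $\sigma(v_B)$. So the
coordinates with index in $S$ all coincide on $\sigma$. Take $j\in S$. Since
$|S|\geq2$, we have $e_j\notin\sigma$. A vertex $b$ of $\tau_0$ with $b_j>0$
lies in $a+\R_+^n$, and hence equals $a$.
\end{proof}

\begin{theorem}\label{cconj}
The complex stability conjecture holds if $n\leq4$, if $s_0>-2$, or if the cone
$\sigma$ is simplicial. It fails for every $n\geq5$.
\end{theorem}
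\begin{proof}
By Theorem \ref{main} and Lemma \ref{unst}, the conjecture fails for $f$
exactly when $\tau_0$ is stable and $\delta>0$. This requires a packing $B$
with $|B|\geq2$. Since $\ell(v_B)=-s_0-|B|$ is not an integer, we then have
$v_B\neq0$, $s_0<-2$ and $n\geq2|B|+1\geq5$. If $\sigma$ is simplicial, each
$a\in B$ has coefficient $1$ in the expression of $\one$ in the extreme rays of
$\sigma$. The other coefficients are positive, so $\tau_0$ is unstable by Lemma
\ref{unst}.

For $n\geq5$, consider
\begin{equation}\label{ex1}
f=x_1x_3+x_1x_4+x_2x_3-x_2x_4+x_5^n+\cdots+x_n^n .
\end{equation}
This polynomial is non-degenerate, and $s_0=-2-(n-4)/n$. The face $\tau_0$ is
the convex hull of its support. The four quadratic exponents form a square, so
$\rho=2$. For $j\leq4$, the $j$-th coordinate equals $1$ on an edge of this
square, and the corresponding binomial has zeros in $\R_0^n$. For $j\geq5$, the
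$j$-th coordinate exceeds $1$ on $\tau_0$. Hence $\tau_0$ is stable, over $\C$
and over $\R$. For the packing $B=\{e_1+e_3,\,e_2+e_4\}$, we have
$\dim\sigma-\dim\sigma(v_B)=3$. Thus $\delta=1$, and the pole is simple.
\end{proof}

The counterexample can also be checked directly, since the quadratic part of
(\ref{ex1}) is a non-degenerate form. The square in it is related to the
$B_2$-facets of \cite{ELT}, which produce false candidate poles of the
topological zeta function.

\section{The real stability conjecture}\label{real}
The real conjecture predicts that the coefficient $\mu(\varphi)$ of
$t^{s_0}(\log t)^{\rho-1}$ does not vanish identically if $\tau_0$ is stable
over $\R$. The polynomial (\ref{ex1}) already contradicts this. We now show
that the additional assumption $\delta=0$ does not save it.

Suppose that $f=\sum_{j=1}^n\varepsilon_jx^{a_j}$, with $\varepsilon_j=\pm1$,
that $\tau_0$ is a simplex of codimension $1$ with vertices $a_j$, and that
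$s_0\notin\Z$. Write $\one=\sum\gamma_ja_j$. By \cite[Theorem 3]{DNS},
$\mu(\varphi)$ is a nonzero constant times $\varphi(0)$ times
\begin{equation}\label{sum}
\sum_{\beta\in\{-1,1\}^n}\exp\Bigl(\frac{\pi i}{2}
\sum_{j=1}^n\varepsilon_j\gamma_j\beta^{a_j}\Bigr).
\end{equation}
Conjecture 2 of \cite{DNS} states that this sum is nonzero if $\tau_0$ is
stable.

\begin{prop}\label{simplex}
For the polynomial in eight variables
$$f=x_1(y_1^4+y_2^2)+x_2(y_2^2+y_3^2)+x_3(y_3^2+y_4^4)-x_1x_2x_3+z^2,$$
the face $\tau_0$ is a stable simplex of codimension $1$, $s_0=-\frac52$ and
$\delta=0$. Nevertheless, the sum \textup{(\ref{sum})} vanishes.
\end{prop}
\begin{proof}
The eight exponents are linearly independent. Indeed, in a linear relation the
coefficients of $z^2$, $x_1y_1^4$ and $x_3y_4^4$ vanish. If $\lambda$ is the
coefficient of $x_1x_2x_3$, those of $x_1y_2^2$ and $x_3y_3^2$ are $-\lambda$,
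and those of $x_2y_2^2$ and $x_2y_3^2$ are $\lambda$. The coordinate $x_2$ then
gives $3\lambda=0$.

All monomials have weight $1$ if $z$ has weight $\frac12$, if $y_1$ and $y_4$
have weight $\frac16$, and if the other variables have weight $\frac13$. So the
exponents span a compact facet of $\Gamma$, and $f$ is non-degenerate. We have
$\gamma_j=\frac14$ for the first six monomials, and $\gamma_j=\frac12$ for the
last two. Hence this facet is $\tau_0$, and $s_0=-\frac52$. The only packing is
the empty one, so $\delta=0$. Each of the variables $y_j$ and $z$ occurs with
an exponent greater than $1$. The coefficient of each $x_j$ in $f$ has zeros
with nonzero real coordinates. So $\tau_0$ is stable.

The sum (\ref{sum}) equals
$$2^5e^{\pi i/4}\sum_{\beta\in\{-1,1\}^3}
\exp\Bigl(\frac{\pi i}{4}(\beta_1+\beta_2+\beta_3-\beta_1\beta_2\beta_3)\Bigr).$$
The expression $\beta_1+\beta_2+\beta_3-\beta_1\beta_2\beta_3$ is $2$ if most
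of the $\beta_j$ are positive, and $-2$ otherwise. So the sum over $\beta$ is
$4i-4i=0$.
\end{proof}

To conclude, we show that the non-vanishing of $\mu(\varphi)$, which is known
for $s_0>-1$, does not extend to stable faces for any value $s_0<-1$.

\begin{prop}\label{range}
For every rational number $s_0<-1$, there is a real polynomial $f$,
non-degenerate over $\R$ and with this value of $s_0$, such that $\tau_0$ is a
stable compact facet, $\delta=0$, and $\mu(\varphi)=0$ for all $\varphi$ with
small support.
\end{prop}
\begin{proof}
By adding squares of new variables, we reduce to $1<\alpha<2$. (For a compact
facet, $\mu(\varphi)$ is a multiple of $\varphi(0)$, so it suffices to consider
product amplitudes.) Write $\alpha=p/q$, with integers $p>q\geq5$. For
$x,y\in\R^p$, put
$$R=|x|^2+|y|^2,\qquad v=(|x|^2-|y|^2)/R,\qquad f=R^q\,v\,Q(v),$$
where $Q$ is an even polynomial of degree at most $4$, positive on $[-1,1]$.
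Then $f$ is a homogeneous polynomial of degree $2q$, which contains the $2q$-th
power of each variable. So $\tau_0$ is the simplex spanned by these powers. It
is stable, $\delta=0$ and $s_0=-\alpha$. The polynomials $f_\gamma$ are the
restrictions of $f$ to coordinate subspaces. By homogeneity, a critical point
of such a restriction is a zero of it. At a zero other than the origin we have
$v=0$ and $dv\neq0$ on the subspace. Hence $f$ is non-degenerate over $\R$.

In polar coordinates, we see that both $Z_+$ and $Z_-$ have residue
$C\varphi(0)J(Q)$ at $s_0$. Here $C>0$, and $J(Q)$ is the value at $s=-\alpha$
of the meromorphic continuation of
$$\int_0^1(vQ(v))^s(1-v^2)^{p/2-1}dv .$$
This value depends continuously on $Q$, and
$$J(1)=\frac{\Gamma(\frac{1-\alpha}{2})\,\Gamma(\frac p2)}
{2\,\Gamma(\frac{p+1-\alpha}{2})}<0 .$$
Take $Q_\varepsilon=(v^2-\frac14)^2+\varepsilon$. Then
$J(Q_\varepsilon)=\varepsilon^{-\alpha}J(Q_\varepsilon/\varepsilon)$ is
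negative for large $\varepsilon$. As $\varepsilon\to0$, the regularized
integral over $[0,\frac14]$ stays bounded, while the integral over
$[\frac14,1]$ tends to $+\infty$. So $J(Q_\varepsilon)=0$ for some
$\varepsilon>0$, and then $\mu(\varphi)=0$ by (\ref{mellin}).
\end{proof}

Since $J(Q_\varepsilon)$ is analytic in $\varepsilon$, its zeros are isolated.
An arbitrarily small change in the coefficients of $f$ therefore makes
$\mu(\varphi)$ nonzero. In particular, part (c) of Theorem \ref{main} cannot
hold for all non-degenerate real $f$, in contrast with part (a).

\end{document}
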